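# The sharp stability radius of expanding FLRW dust universes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constants, the size of the basin of future stability of every ever-expanding FLRW solution of the Einstein–dust equations with $\Lambda\ge0$ and closed oriented slices. No symmetry is assumed, and the dust may rotate. The stability radius is comparable to $\inf_{t\ge0}(\dot a(t)/\dot a(0))^2$, where $a$ is the scale factor. For the flat models of Hadžić and Speck this is $\Lambda^{1/3}$ in initial Hubble units. Smallness is needed only at the level $\rho\in H^s$, $s>3/2$, and stability fails at $s=3/2$. We also obtain the sharp lifespan $\varepsilon^{-3/2}$ for perturbations of size $\varepsilon$ of the Einstein–de Sitter universe.

## 1. Introduction

### 1.1 Setting

We study the Einstein–dust equations with $\Lambda=3\lambda\ge0$:
$$\mathrm{Ric}-\tfrac12Rg+\Lambda g=\rho\,u^\flat\otimes u^\flat,\quad \nabla_uu=0,\quad \operatorname{div}(\rho u)=0,\quad g(u,u)=-1,\quad\rho\ge0. \tag{1.1}$$

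Let $(\Sigma,\bar\gamma)$ be a closed oriented 3-manifold of constant curvature $K\in\mathbb R$. The FLRW solutions are
$$\bar g=-dt^2+a^2\bar\gamma,\qquad u=\partial_t,\qquad \bar\rho=3m/a^3,$$
where $m\geq 0$ and
$$\dot a^2=f(a):=\frac ma-K+\lambda a^2,\qquad \ddot a=\tfrac12f'(a).$$
Put $H=\dot a/a$ and $K_\pm=\max(\pm K,0)$. Any such solution that is expanding at $t=0$ can be rescaled so that
$$a(0)=\dot a(0)=1,\qquad\text{hence}\qquad m-K+\lambda=1.$$
We always use this normalization. We fix $M\ge1$ such that $m,\lambda\le M$ and the injectivity radius of $\bar\gamma$ is at least $1/M$.

*Data* are smooth quadruples $(\gamma,k,\rho_0,\beta)$ on $\Sigma$ satisfying the Einstein constraints. They consist of the induced metric, the second fundamental form, the density $\rho_0\ge0$, and the pullback of $u^\flat$. The FLRW data are $(\bar\gamma,\bar\gamma,3m,0)$. We measure the distance to them by
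$$d_s=\|\gamma-\bar\gamma\|_{H^{s+2}}+\|k-\bar\gamma\|_{H^{s+1}}+\|\rho_0-3m\|_{H^s}+\|\beta\|_{H^{s+1}},$$
where $\|S\|_{H^s}=\|(1+\bar\nabla^*\bar\nabla)^{s/2}S\|_{L^2(\bar\gamma)}$.

### 1.2 Previous results

- Hadžić and Speck [9] proved future stability for $\Lambda>0$ and $\Sigma=\mathbb T^3$, assuming smallness at the level of $d_3$.
- Friedrich [8] treated $\Lambda>0$ on any closed orientable $\Sigma$. He found an open set of data, covering FLRW solutions, whose developments have a smooth future conformal boundary. He does not specify the Sobolev indices.
- Fajman, Ofner and Wyatt [6] treated $\Lambda=0$ and $K<0$. Their data are close to Milne data at the level of $d_4$.
- For $\Lambda=K=0$, Bernhardt, Fajman and Wyatt [2] recently proved stability for polytropic fluids. The corresponding dust solution, the Einstein–de Sitter universe, is linearly unstable.

In the three dust theorems the size of the admissible perturbations is an unspecified function of the background. This dependence matters. When $\Lambda$ is small, a long matter-dominated era precedes the accelerated expansion, and during that era perturbations grow.

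### 1.3 New results

If $\dot a>0$ on $[0,T)$, where $0<T\le\infty$, put
$$\kappa(T)=\inf_{0\le t<T}\dot a(t)^2\in[0,1].$$
A *comoving solution* on $[0,T)\times\Sigma$ is a smooth solution of (1.1) that induces the data at $t=0$, has $u=\partial_t$, and has spacelike slices $\Sigma_t$. Write $h=g+u^\flat\otimes u^\flat$ and let $h_t$ be its pullback to $\Sigma_t$.

**Theorem 1.** *Let $s>3/2$. There are $c_0,C>0$, depending only on $s$ and $M$, with the following property. Suppose that $\dot a>0$ on $[0,T)$ and that*
$$d_s\le\varepsilon,\qquad 0<\varepsilon\le c_0\,\kappa(T).$$
*Then there is a comoving solution on $[0,T)\times\Sigma$, and it satisfies*
$$|a^{-2}h_t-\bar\gamma|_{\bar\gamma}+|a^3\rho-3m|+\int_0^T\sup_{\Sigma_t}|\nabla u^\flat-Hh|_h\,dt\le \frac{C\varepsilon}{\kappa(T)}. \tag{1.2}$$

*If $T=\infty$, this solution is the whole future of $\Sigma$ in the maximal globally hyperbolic development, and it is future causally geodesically complete. The fields $a^{-2}h_t$ and $a^3\rho$ converge uniformly. With the Weyl tensor measured in the rest frame of $u$,*
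$$H^{-1}|\nabla u^\flat-Hh|+H^{-2}|\mathrm{Weyl}|\to0\quad\text{uniformly}.$$
*If moreover $\Lambda>0$, then $|\nabla u^\flat-Hh|=O(a^{-2})$ and $|\mathrm{Weyl}|=O(a^{-3})$.*

Define the *stability radius* $r_s$ as the supremum of all $r\in[0,1]$ such that every data set with $d_s<r$ has a future causally geodesically complete maximal development.

**Theorem 2.** *Suppose that $\dot a>0$ for all $t\ge0$.*

*(a) If $s>3/2$, then $c_0\,\kappa(\infty)\le r_s\le C\kappa(\infty)$, with constants depending only on $s$ and $M$.*

*(b) If $0\le s\le3/2$ and $m>0$, then $r_s=0$.*

**Corollary 3.** *Let $s>3/2$. All constants below depend only on $s$ and $M$.*

*(a) If $K\le0$, then $r_s\approx|K|+\Lambda^{1/3}$. In the setting of [9], $r_s\approx\Lambda^{1/3}$.*

*(b) Let $K=\Lambda=0$ and let $\varepsilon$ be small. All data with $d_s\le\varepsilon$ have a comoving solution up to time $C^{-1}\varepsilon^{-3/2}$. For some such data, a dust line ends in a curvature singularity by proper time $C\varepsilon^{-3/2}$.*

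Thus the theorem of [9] is improved in three ways:

1. The smallness condition has the optimal size, uniformly in the background.
2. The index in the smallness condition drops from $s=3$ to the optimal range $s>3/2$.
3. All signs of $K$ and all $\Lambda\ge0$ are covered, including closed models that linger arbitrarily long near the Einstein static universe.

To my knowledge, Theorem 1, and with it every lower bound above, is new. The upper bounds use the classical Lemaître–Tolman–Bondi solutions. The exponent $1/3$ is familiar from the spherical collapse model [14].

We work with smooth data throughout, and only their *size* is measured in $d_s$. We do not address the smooth conformal boundary or the non-FLRW backgrounds of [8].

### 1.4 Method and conventions

We use the $1+3$ equations of Ehlers, Trümper, Hawking and Ellis (see [11]). Friedrich [7] used such equations for the local problem. Our energies are of Bel–Robinson type, as in [1]. The proof has three main ingredients.

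- The norms of the perturbed velocity gradient and curvature form, up to integrable errors, a subsolution of the scalar Jeans equation. This gives the linear growth rate with no loss.
- For $K>0$, a modified derivative removes a commutator that would otherwise cost a logarithm.
- We freeze the geometry of the true solution and run a Bona–Smith approximation [3] for the resulting semilinear system. This reaches $s>3/2$ using only integer-order estimates.

We use the following standard results.

**(LT)** Smooth data for (1.1) have a smooth maximal globally hyperbolic development. Solutions are locally unique up to isometry, in each time direction, and every globally hyperbolic development embeds in the maximal one [4, 5, 7].

**(SH)** A semilinear symmetric hyperbolic system with smooth coefficients on $[0,\tau]\times\Sigma$ has a unique local smooth solution for smooth data. The solution continues as long as it stays bounded [13, Ch. 16].

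Constants in $\lesssim$ and $\approx$ depend only on $s$ and $M$ unless stated otherwise. The manifolds $(\Sigma,\bar\gamma)$ have uniformly bounded geometry. Hence the Sobolev, product and composition estimates hold on them with uniform constants. In particular,
$$\|\phi\|_{L^6}\lesssim\|\phi\|_{H^1},\qquad \|\phi\|_{L^\infty}\lesssim\|\phi\|_{L^6}^{1/2}\|\phi\|_{W^{1,6}}^{1/2}. \tag{1.3}$$
While $\dot a>0$ we have
$$a\ge1,\qquad 0<H\lesssim1,\qquad \dot H=\frac K{a^2}-\frac{3m}{2a^3},\qquad|\dot H|+|\ddot H|\lesssim a^{-2}. \tag{1.4}$$

## 2. Comoving geometry

### 2.1 Horizontal calculus

Consider a comoving solution. Since $u$ is a unit geodesic field, its flow preserves $u^\flat$. Therefore
$$g=-(dt-\beta)^2+h_t,$$
with $\beta$ independent of $t$.

Tensors on $u^\perp$ are called *horizontal*. We identify them with tensors on $\Sigma$ through $z\mapsto z+\beta(z)u$, and we measure them with $h$. Indices $b,c,d$ refer to an oriented orthonormal horizontal frame.

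For a horizontal tensor $S$, let $\dot S=\nabla_uS$ and let $DS$ be the horizontal projection of $\nabla S$. Put $v=Dt$, which corresponds to $\beta$. Then $D\phi=\dot\phi\,v$ for a function $\phi$ of $t$ alone. The projected connection along $\Sigma_t$ is
$$\nabla^\Sigma S=DS-v\otimes\dot S. \tag{2.1}$$
We write $S*S'$ for any real-bilinear expression with constant coefficients in oriented orthonormal frames.

Let $\chi_{bc}=g(\nabla_{e_b}u,e_c)$, and let $E,B$ be the electric and magnetic parts of the Weyl tensor. Our unknowns are
$$X=\chi-Hh,\qquad Q=E+\tfrac16(\rho-\bar\rho)h+\mathrm iB.$$
The tensor $X$ need not be symmetric.

Let $\mathsf R_d$ be the rotation generator $z\mapsto e_d\times z$, extended to tensors as a derivation. It is skew, and $[\mathsf R_b,\mathsf R_c]=\epsilon_{bcd}\mathsf R_d$. We have
$$(DS)^{\boldsymbol\cdot}=D\dot S-H\,DS+X*DS+Q*S, \tag{2.2}$$
$$[D_b,D_c]S=-Ka^{-2}\epsilon_{bcd}\mathsf R_dS+X*\dot S+(Q+HX+X*X)*S. \tag{2.3}$$

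To see this, choose a frame that is parallel at a point for the projected connection. There $[u,e_b]=-\chi_{bc}e_c$ and $[e_b,e_c]=(\chi_{bc}-\chi_{cb})u$. The curvature of the projected connection is
$$\hat R(z_1,z_2)z=(R(z_1,z_2)z)^\perp-\chi(z_2,z)\nabla_{z_1}u+\chi(z_1,z)\nabla_{z_2}u.$$
By (1.1),
$$(R(u,e_b)z)^\perp=B*z,\qquad (R(e_b,e_c)z)^\perp=(\tfrac\rho3+\lambda)(z_ce_b-z_be_c)+E*z.$$
Finally, $\bar\rho/3+\lambda-H^2=K/a^2$ and $z_ce_b-z_be_c=-\epsilon_{bcd}\mathsf R_dz$. This proves (2.2) and (2.3).

We also have the transport equations
$$\dot v_b=-\chi_{bc}v_c,\qquad\partial_t(a^{-2}h_t)=2a^{-2}\operatorname{sym}X,\qquad(a^3\rho)^{\boldsymbol\cdot}=-a^3\rho\operatorname{tr}X. \tag{2.4}$$

### 2.2 A modified derivative

We consider tensors with two distinguished last indices and any number of preceding derivative indices. Split $\mathsf R_d=J_d+L_d$, where $J_d$ acts on the last two indices and $L_d$ on the others. Define
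$$\sigma=\frac{\sqrt{K_+}}a,\qquad \mathcal D_b=D_b+\sigma(J_b-L_b),\qquad\mathcal C=J_c(D_c-\sigma L_c).$$
On a round sphere, $\mathcal D$ combines the two flat Cartan–Schouten connections.

On symmetric 2-tensors, $\frac12\mathcal C=\frac12J_cD_c$ is the usual symmetrized curl. It annihilates multiples of $h$.

**Lemma 4.** *We have*
$$\begin{aligned}(\mathcal D\mathcal CS-\mathcal C\mathcal DS)_b={}&K_-a^{-2}\epsilon_{bcd}J_c(J_d+L_d)S\\&+X*\dot S+(Q+HX+X*X+\sigma Hv)*S.\end{aligned}$$

*Proof.* Put $P_b=\sigma(J_b-L_b)$. In $\mathcal C\mathcal DS$ the generator $L_c$ also acts on the new index $b$. Apart from terms containing $D\sigma=-\sigma Hv$, the left side therefore equals
$$J_c[D_b,D_c]S+[P_b,J_c]D_cS-\sigma[P_b,J_cL_c]S+\sigma\epsilon_{bcd}J_c(D_d+P_d)S.$$
Since $[P_b,J_c]=\sigma\epsilon_{bcd}J_d$, the two first-order terms cancel. Moreover,
$$-\sigma[P_b,J_cL_c]=2\sigma^2\epsilon_{bcd}J_cL_d,\qquad \sigma\epsilon_{bcd}J_cP_d=\sigma^2\epsilon_{bcd}J_c(J_d-L_d).$$
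Their sum is $\sigma^2\epsilon_{bcd}J_c(J_d+L_d)$. Now use (2.3) and $\sigma^2-Ka^{-2}=K_-a^{-2}$. ∎

For a complex tensor $y$, put $Z_c[y]=\frac12\langle\mathrm iJ_cy,y\rangle$. This is real, and $|Z[y]|\le|y|^2$. The operators $\mathrm iJ_c$ and $J_cL_c$ are Hermitian, so
$$\operatorname{div}Z[y]=D_cZ_c[y]=\operatorname{Re}\langle\mathrm i\,\mathcal Cy,y\rangle.$$
Let $d\mu=a^{-3}d\mathrm{vol}_{h_t}$. The divergence theorem for the vector field $|y|^2u+Z[y]$ gives
$$\frac d{dt}\int_{\Sigma_t}(|y|^2+v\cdot Z[y])\,d\mu=\int_{\Sigma_t}\Big(2\operatorname{Re}\langle\dot y+\tfrac{\mathrm i}2\mathcal Cy,y\rangle+|y|^2\operatorname{tr}X-3H\,v\cdot Z[y]\Big)d\mu. \tag{2.5}$$
The same identity holds with $J_cD_c$ in place of $\mathcal C$.

### 2.3 The evolution system

The Riccati and continuity equations along $u$ are
$$\dot\chi+\chi^2=-E-(\tfrac\rho6-\lambda)h,\qquad\dot\rho=-\rho\operatorname{tr}\chi.$$
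Let $\hat X$ be the symmetric trace-free part of $X$, that is, the shear. The Bianchi identities [11, (34)–(35)] for geodesic dust have the form
$$\dot E+(\operatorname{tr}\chi)E-\operatorname{curl}B+\tfrac12\rho\hat X=X*E,\qquad \dot B+(\operatorname{tr}\chi)B+\operatorname{curl}E=X*B.$$
The cosmological constant does not enter them.

For a pair $V=(\xi,\zeta)$, with $\xi$ real and $\zeta$ complex and symmetric in its last two indices, define
$$\mathcal LV=\Big(\dot\xi+2H\xi+\operatorname{Re}\zeta,\ \ \dot\zeta+3H\zeta+\tfrac12\bar\rho\operatorname{sym}\xi+\tfrac{\mathrm i}2\mathcal C\zeta\Big).$$
Here $\operatorname{sym}$ acts on the last two indices. Subtracting the background equations, we find that $U=(X,Q)$ solves
$$\mathcal LU=N(U,U),\qquad N(V,V')=(\xi*\xi',\ \xi*\zeta'), \tag{2.6}$$
for a fixed bilinear map $N$.

If the geometry is regarded as given, then $\mathcal LV=N(V,V)$ is a semilinear symmetric hyperbolic system for $V$. Indeed, by (2.1) the coefficient of $\dot\zeta$ is $1+\frac{\mathrm i}2v_cJ_c\ge1-|v|$. This is positive because the slices are spacelike.

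## 3. The weights

Write $\kappa=\kappa(T)>0$. Let $p,q$ solve the Jeans system
$$\dot p=\frac qa,\qquad\dot q=\frac{3m}{2a^2}\,p,\qquad p(0)=q(0)=1.$$
Set
$$\ell=\exp\Big(\frac{K_-}2\int_0^t\frac{dt'}a\Big),\qquad w_1=\frac{\ell p}{a^2},\qquad w_2=\frac{\ell q}{a^3}.$$

**Lemma 5.** *On $[0,T)$ we have*
$$w_1\ge a^{-2},\qquad aw_2\lesssim w_1,\qquad a\bar\rho\,w_1\lesssim w_2, \tag{3.1}$$
$$q+aw_1+\int_0^T(1+\dot a)w_1\,dt\lesssim\kappa^{-1}. \tag{3.2}$$

*Proof.* The functions $p,q,\ell$ are nondecreasing and at least $1$. The ratios $z_1=q/p$ and $z_2=p/(aq)$ satisfy
$$a\dot z_1\le\tfrac{3m}2-z_1^2,\qquad a\dot z_2\le1-\tfrac{3m}2z_2^2.$$
Hence $z_1\lesssim1$ and $mz_2\lesssim1$. This is (3.1).

For (3.2) we may assume, by exhaustion, that $T<\infty$ and $\dot a>0$ on $[0,T]$. Put $a_T=a(T)$.

*Step 1: $q+\int_0^Tpa^{-2}dt\lesssim\kappa^{-1}$.*

If $\kappa\ge\frac12$, then $a\ge1+t/\sqrt2$. Also
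$$(pa^{-1/2}+q)^{\boldsymbol\cdot}\lesssim a^{-3/2}(pa^{-1/2}+q).$$
So $pa^{-1/2}+q\lesssim1$, and the claim follows.

Suppose $\kappa<\frac12$. Since $f\ge1-m$ on $[1,\infty)$, we have $m>\frac12$. Let $a_*\in(1,a_T]$ minimize $f$ on $[1,a_T]$. We have the exact identity
$$f(a)=\kappa+f'(a_*)(a-a_*)+\Big(\frac m{aa_*^2}+\lambda\Big)(a-a_*)^2.$$
The linear term is nonnegative on $[1,a_T]$. If $a_*<a_T$, then $f'(a_*)=0$, so that $\lambda=m/(2a_*^3)$. In either case,
$$f(a)\ge\kappa+\frac{(a-a_*)^2}{4a_*^3}\quad\text{on }[1,a_T],\qquad f(a_T)\le\kappa+\frac{3m\,a_T^2}{2a_*^3}.$$
Put $G(t)=\int_0^t\dot a^{-2}dt'=\int_1^{a(t)}f^{-3/2}da$. The preceding bounds give
$$G(T)\le\min\big(a_T\kappa^{-3/2},\,4a_*^{3/2}\kappa^{-1}\big),\qquad H(T)\lesssim\frac{\sqrt\kappa}{a_T}+a_*^{-3/2}.$$
Therefore $H(T)G(T)\lesssim\kappa^{-1}$.

The functions $q$, $H$ and $HG$ all solve $(a^2\dot y)^{\boldsymbol\cdot}=\frac{3m}{2a}y$; the solution $HG$ is due to Heath [10]. Comparing initial values gives
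$$q=H\big(1+(3m-K)G\big).$$
Thus $q(T)\lesssim\kappa^{-1}$. Since $\int_0^Tpa^{-2}dt=\frac2{3m}(q(T)-1)$, Step 1 is proved.

*Step 2: $\int_0^Tw_1\,dt\lesssim\kappa^{-1}$.*

If $K\ge0$, then $\ell=1$ and this is Step 1. If $K<0$, then $m+K_-+\lambda=1$. So $K_-\le1$ and $\dot a^2\ge\max(a^{-1},K_-)$. Hence
$$\int_0^t\frac{dt'}a\le K_-^{-1/2}\big(2+\log_+(K_-a)\big).$$
It follows that
$$\ell\lesssim\max(1,K_-a)^{1/2},\qquad p\lesssim\kappa^{-1}K_-^{-1/2}\big(1+\log_+(K_-a)\big). \tag{3.3}$$
Step 1 handles the region $K_-a\le1$. In the remaining region, use $dt\le K_-^{-1/2}da$ and substitute $y=K_-a$. Its contribution is
$$\lesssim\kappa^{-1}\int_1^\infty y^{-3/2}(1+\log y)\,dy\lesssim\kappa^{-1}.$$

*Step 3.* In all cases $K_-\le\dot a$, so $\dot\ell/\ell\le H/2$. Consequently
$$(aw_1)^{\boldsymbol\cdot}+\tfrac12\dot a\,w_1\le aw_2\lesssim w_1.$$
Integrating and using Step 2 finishes the proof. ∎

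## 4. Estimates on the geometry of a given solution

Since $d_s$ increases with $s$, we assume $\frac32<s\le2$ in Sections 4 and 5.

For a pair $V=(\xi,\zeta)$ we always use the weighted pointwise norm
$$|V|=\frac{|\xi|}{w_1}+\frac{|\zeta|}{w_2}.$$
Derivatives act on the components and not on the weights. Thus $|N(V,V')|\lesssim w_1|V||V'|$. For tensors or pairs, with $L^r=L^r(\Sigma_t,d\mu)$, put
$$\|S\|_{(j)}=\sum_{n\le j}\|a^nD^nS\|_{L^2},\qquad\|S\|_*=\|S\|_{L^\infty}+\|S\|_{L^3}+\|aDS\|_{L^3}.$$

### 4.1 The initial slice

**Lemma 6.** *Let $d_s\le\varepsilon$ with $\varepsilon$ small, and put $U_0=U|_{t=0}$. At $t=0$,*
$$\|U_0\|_{H^s}+\|\nabla^\Sigma-\bar\nabla\|_{H^s}+\|h_0-\bar\gamma\|_{L^\infty}+\|(v,\nabla^\Sigma v)\|_{L^3\cap L^\infty}\lesssim\varepsilon. \tag{4.1}$$
*If $\mathcal LV=N(V,V)$ and $\|V|_{t=0}\|_{H^s}\le\|U_0\|_{H^s}$, then $\|V(0)\|_*\lesssim\varepsilon$.*

*Proof.* Let $n$ be the future unit normal and $\langle\beta\rangle=(1+|\beta|_\gamma^2)^{1/2}$. Then $u=\langle\beta\rangle n+\beta^\sharp$. Under our identification,
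$$h_0=\gamma+\beta\otimes\beta,\qquad\chi=\langle\beta\rangle k+\nabla^\gamma\beta,$$
$$\nabla^\Sigma_zz'=\nabla^\gamma_zz'-\langle\beta\rangle^{-1}k(z,z')\beta^\sharp+\beta(z')\,h_0^{-1}\chi(z,\cdot).$$
The Gauss, Codazzi and Einstein equations express the full spacetime curvature along $\Sigma_0$ algebraically in terms of $\gamma$, $\mathrm{Riem}(\gamma)$, $k$, $\nabla^\gamma k$, $\rho_0$ and $\beta$.

Thus $U_0$ and $\nabla^\Sigma-\bar\nabla$ are smooth functions, vanishing at the origin, of
$$\bar\nabla^{\le2}(\gamma-\bar\gamma),\qquad\bar\nabla^{\le1}(k-\bar\gamma),\qquad\rho_0-3m,\qquad\bar\nabla^{\le1}\beta.$$
These arguments are $O(\varepsilon)$ in $H^s$. The composition estimate and the embedding $H^s\subset L^\infty\cap W^{1,3}$ give (4.1).

At $t=0$ the equation for $V$ gives $|\dot V|\lesssim|V|+|DV|$. By (2.1) and the smallness of $v$, we get $|DV|\lesssim|V|+|\nabla^\Sigma V|$. The last assertion follows from the same embedding. ∎

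### 4.2 The bootstrap assumption

For the rest of this section, assume that a comoving solution exists on $[0,T']\times\Sigma$, with $T'<T$, and that
$$\|U(t)\|_*\le\delta\quad\text{on }[0,T'],\qquad\varepsilon\le\delta\le c_1\kappa. \tag{4.2}$$
Here $c_1=c_1(s,M)$ is small. No constant below depends on $\delta$ or $T'$.

Put $\vartheta=\delta(1+\dot a)w_1$. Lemma 5 gives
$$\|X\|_*+a\|Q\|_*\lesssim\delta w_1,\qquad\frac{\delta(1+\dot a)}{a^2}\le\vartheta,\qquad\delta aw_1+\int_0^{T'}\vartheta\,dt\lesssim\frac\delta\kappa\le c_1. \tag{4.3}$$

**Lemma 7.** *On $[0,T']$ we have*
$$|a^{-2}h_t-\bar\gamma|_{\bar\gamma}+|a^3\rho-3m|\lesssim\delta/\kappa,\qquad\|v\|_*\lesssim\delta/a.$$

*Proof.* Integrate (2.4) along the flow lines, using $\int\|X\|_{L^\infty}dt\lesssim\delta/\kappa$. This gives the first estimate and the pointwise bound $a|v|\lesssim|v(0)|$. In particular $d\mu\approx d\mathrm{vol}_{\bar\gamma}$.

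By (2.2) and (2.4),
$$(a^2Dv)^{\boldsymbol\cdot}=X*a^2Dv+aDX*av+aQ*av-\dot H\,av\otimes av.$$
The last three terms are $O(\delta^2w_1)$ in $L^3$. Initially $\|Dv\|_{L^3}\lesssim\varepsilon$, by (2.1), (2.4) and (4.1). Gronwall's inequality and (4.3) give $\|a^2Dv\|_{L^3}\lesssim\delta$. ∎

By (2.1), Lemma 7 and Kato's inequality, every horizontal tensor satisfies on $\Sigma_t$
$$\big|d|S|\big|_{\bar\gamma}\lesssim a|DS|+\delta|\dot S|. \tag{4.4}$$
So (1.3) can be applied to $|S|$ without any control on derivatives of $h_t$.

### 4.3 The main estimate

**Proposition 8.** *Let $V,V'$ be smooth solutions of $\mathcal LV=N(V,V)$ on $[0,\tau]\times\Sigma$, where $\tau\le T'$. Assume that $\|V\|_*,\|V'\|_*\le\delta$ there, and put $W=V-V'$. Then on $[0,\tau]$,*
$$\|W\|_*\lesssim\|W\|_{(1)}^{1/2}\|W\|_{(2)}^{1/2}, \tag{4.5}$$
$$\|W(t)\|_{(1)}\lesssim\|W|_{t=0}\|_{H^1},\qquad\|V(t)\|_{(2)}\lesssim\|V|_{t=0}\|_{H^2}. \tag{4.6}$$

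*Proof.* **Step 1: time derivatives and Sobolev inequalities.**

Put $F=\mathcal LW=N(W,V)+N(V',W)$. Then $|F|\lesssim\delta w_1|W|$. The equation, (3.1) and (4.3) give
$$a|\dot W|\lesssim(1+\dot a)|W|+a|DW|. \tag{4.7}$$
Since $1+\dot a\lesssim a$, the right side of (4.4) for $W$ is $\lesssim|W|+a|DW|$. Hence $\|W\|_{L^6}\lesssim\|W\|_{(1)}$. Hölder's inequality $L^3\cdot L^6\subset L^2$ now gives
$$\|F\|_{(1)}\lesssim\delta w_1\|W\|_{(1)}. \tag{4.8}$$

Apply $D$ to $\mathcal LW=F$, and use (1.4), (2.2), (3.1) and (4.8). We obtain
$$\|a^2D\dot W\|_{L^2}+\|a^2(DW)^{\boldsymbol\cdot}\|_{L^2}\lesssim(1+\dot a)\|W\|_{(2)}. \tag{4.9}$$
Applying (4.4) to $DW$, we therefore have
$$\|W\|_{L^6}\lesssim\|W\|_{(1)},\qquad\|aDW\|_{L^6}\lesssim\|W\|_{(2)}. \tag{4.10}$$
The second inequality in (1.3) bounds $\|W\|_{L^\infty}$ by the right side of (4.5). Interpolation between $L^2$ and $L^6$ does the same for the two $L^3$ norms. This proves (4.5).

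If $V'=0$, then (4.10) also gives
$$\|F\|_{(2)}\lesssim w_1\big(\|V\|_{L^\infty}\|V\|_{(2)}+\|aDV\|_{L^3}\|aDV\|_{L^6}\big)\lesssim\delta w_1\|V\|_{(2)}.$$

From now on, either $j=1$, or $j=2$ and $V'=0$. In both cases
$$\|F\|_{(j)}\lesssim\vartheta\|W\|_{(j)}. \tag{4.11}$$

**Step 2: initial values.** We claim that $\|W(0)\|_{(j)}\lesssim\|W|_{t=0}\|_{H^j}$.

At $t=0$, (2.1) and (4.7) give $|DW|\lesssim|W|+|\nabla^\Sigma W|$. Together with (4.1), this settles $j=1$.

For $j=2$ we have $W=V$. Differentiating the equation with $D$ and with $\nabla_u$, and using (2.2), gives at $t=0$
$$|D\dot V|+|(DV)^{\boldsymbol\cdot}|+|\ddot V|\lesssim|V|+|DV|+|D^2V|.$$
By (2.1),
$$D^2V=\nabla^\Sigma(\nabla^\Sigma V+v\otimes\dot V)+v\otimes(DV)^{\boldsymbol\cdot}.$$
Since $|v|+|\nabla^\Sigma v|\lesssim\varepsilon$, absorption gives $|D^2V|\lesssim\sum_{n\le2}|(\nabla^\Sigma)^nV|$. The difference $\nabla^\Sigma-\bar\nabla$ is bounded in $L^\infty\cap W^{1,3}$, so the claim follows.

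**Step 3: commutation.**

Let $S=(\xi,\zeta)$ be a pair with any number of derivative indices. By (2.2), Lemma 4 and $\dot\sigma=-H\sigma$,
$$(\mathcal L+H)\mathcal DS-\mathcal D\mathcal LS=(0,K_-a^{-2}\mathcal A\zeta)+\mathcal ES. \tag{4.12}$$
Here $\mathcal A$ is a linear map with constant coefficients, and
$$\mathcal ES=X*DS+X*\dot S+\Phi*S+(0,H\bar\rho\,v*\xi),$$
$$\Phi=(Q,\ HX,\ X*X,\ \dot Hv,\ \sigma Hv).$$
The first three terms of $\mathcal ES$ act separately on the two components of $S$.

For a function $\phi(t)$, Lemma 7 gives $\|\phi S\|_*\lesssim(|\phi|+|\dot\phi|)\|S\|_*$. By (1.4),
$$|\phi|+|\dot\phi|\lesssim(1+\dot a)a^{-2}\qquad\text{for }\phi=\dot H\text{ and }\phi=\sigma H.$$
By (3.1), the same bound holds for $(w_1/w_2)(|\phi|+|\dot\phi|)$ when $\phi=H\bar\rho$. With (4.3) and Lemma 7, we conclude that
$$(1+\dot a)\|X\|_*+a\|\Phi\|_*+a\frac{w_1}{w_2}\|H\bar\rho\,v\|_*\lesssim\vartheta.$$

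It follows that
$$\|a\,\mathcal EW\|_{L^2}\lesssim\vartheta\|W\|_{(1)},\qquad\|a^2\mathcal D\mathcal EW\|_{L^2}+\|a^2\mathcal E\mathcal DW\|_{L^2}\lesssim\vartheta\|W\|_{(2)}. \tag{4.13}$$
Indeed, there are two kinds of terms.

- If the coefficient is not differentiated, put it in $L^\infty$. Estimate the other factor in $L^2$, using (4.7) and (4.9) for time derivatives.
- If the coefficient is differentiated, put it in $L^3$. The other factor is $W$, $aDW$ or $a\dot W$. Estimate it in $L^6$ by (4.7) and (4.10).

Put $W_n=\mathcal D^nW=(\xi_n,\zeta_n)$ and $F_n=(\mathcal L+nH)W_n$. Since $a\sigma+a^2|D\sigma|\lesssim1$, we have
$$\sum_{n\le j}\|a^nW_n\|_{L^2}\approx\|W\|_{(j)}.$$
By (4.12),
$$F_0=F,\qquad F_{n+1}=\mathcal DF_n+(0,K_-a^{-2}\mathcal A\zeta_n)+\mathcal EW_n-n\dot H\,v\otimes W_n.$$
If $K_-\ne0$, then $\mathcal D=D$. Also $a^2|D(a^{-2})|=2H|v|\lesssim\vartheta$. Hence (4.11) and (4.13) give, for $n\le j$,
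$$F_n=(0,K_-a^{-2}\mathcal A_n\zeta_{n-1})+F_n',\qquad\|a^nF'_n\|_{L^2}\lesssim\vartheta\|W\|_{(j)}. \tag{4.14}$$
Here $\mathcal A_0=0$, and $\|\mathcal A_n\|\le C_0$ for an absolute constant $C_0\ge1$.

**Step 4: comparison with the Jeans system.**

Let $\nu=1/(4C_0)$ and put
$$x_n=\nu^na^{n+2}\xi_n,\qquad y_n=\nu^na^{n+3}\zeta_n.$$
By (4.14),
$$\dot x_n=-\frac1a\operatorname{Re}y_n+O_{L^2}\big(\vartheta\,\ell p\,\|W\|_{(j)}\big),$$
$$\dot y_n+\frac{\mathrm i}2\mathcal Cy_n=-\frac{3m}{2a^2}\operatorname{sym}x_n+\frac{\nu K_-}a\mathcal A_ny_{n-1}+O_{L^2}\big(\vartheta\,\ell q\,\|W\|_{(j)}\big).$$
The last error includes the term in which $\mathcal C$ falls on $a^{n+3}$. That term has size $O(H|v||y_n|)=O(\vartheta|y_n|)$.

Define
$$\mathcal X^2=\sum_{n\le j}\int|x_n|^2d\mu,\qquad\mathcal Y^2=\sum_{n\le j}\int\big(|y_n|^2+v\cdot Z[y_n]\big)d\mu,$$
$$\mathcal N=\max\Big(\frac{\mathcal X}{\ell p},\frac{\mathcal Y}{\ell q}\Big).$$
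Then $\mathcal Y^2=(1+O(\delta/a))\sum_n\|y_n\|_{L^2}^2$ and $\mathcal N\approx\|W\|_{(j)}$. From $\partial_td\mu=\operatorname{tr}X\,d\mu$, (2.5) and Cauchy–Schwarz we get
$$\tfrac12(\mathcal X^2)^{\boldsymbol\cdot}\le\mathcal X\Big(\frac{\mathcal Y}a+C\vartheta\,\ell p\,\mathcal N\Big),$$
$$\tfrac12(\mathcal Y^2)^{\boldsymbol\cdot}\le\mathcal Y\Big(\frac{3m}{2a^2}\mathcal X+\frac{K_-}{2a}\mathcal Y+C\vartheta\,\ell q\,\mathcal N\Big).$$
In the two coupling terms, the factors $1+O(\delta/a)$ have been absorbed in the errors. This uses $\delta a^{-2}\le\vartheta$ together with $q\lesssim p$ and $mp\lesssim aq$, which are (3.1).

On the other hand,
$$(\ell p)^{\boldsymbol\cdot}\ge\frac{\ell q}a,\qquad(\ell q)^{\boldsymbol\cdot}=\frac{3m}{2a^2}\ell p+\frac{K_-}{2a}\ell q.$$
Differentiate whichever of $(\mathcal X/\ell p)^2$ and $(\mathcal Y/\ell q)^2$ attains the maximum. Since $\mathcal X\le\ell p\,\mathcal N$ and $\mathcal Y\le\ell q\,\mathcal N$, the terms without $\vartheta$ have a nonpositive sum.

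Thus the Lipschitz function $\mathcal N^2$ satisfies $(\mathcal N^2)^{\boldsymbol\cdot}\le C\vartheta\mathcal N^2$ almost everywhere. By (4.3), $\mathcal N(t)\lesssim\mathcal N(0)$. With Step 2, this proves (4.6). ∎

### 4.4 Improving the bootstrap assumption

**Proposition 9.** *There is $C_1=C_1(s,M)\ge1$ such that $\|U(0)\|_*\le C_1\varepsilon$, and such that (4.2) with $\delta=2C_1\varepsilon$ implies $\|U\|_*\le C_1\varepsilon$ on $[0,T']$.*

*Proof.* For $n\ge0$, let $\Pi_n$ be the spectral projection of $1+\bar\nabla^*\bar\nabla$ onto $[0,4^n]$, and let $\Pi_{-1}=0$. These projections preserve reality and symmetry. By (4.1),
$$\|\Pi_nU_0\|_{H^2}\lesssim2^{(2-s)n}\varepsilon,\qquad\|(\Pi_n-\Pi_{n-1})U_0\|_{H^1}\lesssim2^{(1-s)n}\varepsilon.$$
Let $V^n$ solve $\mathcal LV^n=N(V^n,V^n)$ with data $\Pi_nU_0$, so that $V^{-1}=0$. The operator $\mathcal L$ is always that of the true solution, so these data need not satisfy any constraint. By Lemma 6, $\|V^n(0)\|_*+\|U(0)\|_*\lesssim\varepsilon$.

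Suppose that $V^0,\dots,V^n$ exist on $[0,\tau]$ and satisfy $\|V^l\|_*\le\delta$ there. Proposition 8 gives
$$\|V^n\|_*\le\sum_{l=0}^n\|V^l-V^{l-1}\|_*\lesssim\sum_{l\ge0}2^{(3/2-s)l}\varepsilon\lesssim\varepsilon.$$
Choose $C_1$ larger than the constants in this bound and in the initial bound. Then $\|V^n\|_*\le\delta/2$. By induction on $n$, continuity and (SH), every $V^n$ exists on $[0,T']$ and satisfies $\|V^n\|_*\le C_1\varepsilon$.

Now apply Proposition 8 to $U$ and $V^n$:
$$\|U-V^n\|_*\lesssim\|(1-\Pi_n)U_0\|_{H^1}^{1/2}\|U_0\|_{H^2}^{1/2}.$$
The right side tends to zero because $U_0$ is smooth. ∎

## 5. Proof of Theorem 1

Take $\delta=2C_1\varepsilon$ and $c_0=c_1/(2C_1)$.

**Lemma 10.** *Suppose that a comoving solution exists on $[0,T')\times\Sigma$, with $T'<T$, and satisfies $\|U\|_*\le\delta$. Then it extends as a comoving solution past $T'$.*

*Proof.* In this proof constants may depend on $T'$, on the data and on the order of differentiation.

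Put $\Psi=(X,Q,v)$, and let $\mathbf D$ stand for either $D$ or $\nabla_u$. By Lemma 7, (2.4) and (4.7), $\Psi$ is bounded in $L^\infty$ and $\mathbf D\Psi$ is bounded in $L^3$. Let
$$\mathsf E_n=\sum_{l\le n}\|\mathbf D^l\Psi\|_{L^2}.$$
By (1.3) and (4.4), $\|\mathbf D^l\Psi\|_{L^6}\lesssim\mathsf E_{l+1}$ and $\|\mathbf D^l\Psi\|_{L^\infty}\lesssim\mathsf E_{l+2}$.

Commute (2.6) and the equation for $v$ with $\mathbf D^n$, using (2.2) and (2.3). The principal part is unchanged. Each remaining term is either bounded, or is a bounded factor times
$$\mathbf D^{n_1}\Psi*\dots*\mathbf D^{n_r}\Psi,\qquad n_1\ge\dots\ge n_r\ge1,\qquad n_1+\dots+n_r\le n.$$
Assume inductively that $\mathsf E_{n-1}$ is bounded. We claim that each such product is $O(\mathsf E_n)$ in $L^2$. This is clear if $r=1$. If $r\ge2$, put the first factor in $L^6$. It remains to bound the product of the others in $L^3$.

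- For $n=2$, this is the known bound on $\mathbf D\Psi$.
- For $n\ge3$, the other factors have order at most $n-2$. At most two have order $n-2$, and these are bounded in $L^6$. The rest are bounded in $L^\infty$.

By (2.5) and Gronwall's inequality, $\mathsf E_n$ is bounded. Hence every $\mathbf D^n\Psi$ is bounded pointwise.

Take local coordinates on $\Sigma$ and a horizontal orthonormal frame that is parallel along $u$. Put $\theta_{ib}=g(\partial_i,e_b)$ and $\Gamma_{ibc}=g(\nabla_{\partial_i}e_b,e_c)$. For the frame components of a horizontal tensor $S$ we have
$$\partial_t\theta=\chi*\theta,\qquad\partial_t\Gamma=\theta*Q,\qquad\partial_iS=\theta*DS-\beta_i\dot S+\Gamma*S.$$
A coordinate derivative of $\chi$ or $Q$ of order $n$ involves at most $n-1$ derivatives of $\theta$ and $\Gamma$. By induction, all coordinate derivatives of $\theta$, $\Gamma$ and $\Psi$ are bounded.

Since $h_{ij}=\theta_{ib}\theta_{jb}$, the fields $g$ and $\rho$ extend smoothly to $t=T'$. By Lemma 7, $h_{T'}$ is nondegenerate and $|v|\le\frac12$. So $\Sigma_{T'}$ is spacelike. Apply (LT) to the data on $\Sigma_{T'}$ and flow along $u$ to obtain the extension. ∎

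**Existence and estimates.** By (LT) and the bound $\|U(0)\|_*\le\delta/2$, a comoving solution with $\|U\|_*\le\delta$ exists for a short time. Proposition 9 improves this bound to $\delta/2$, and Lemma 10 continues the solution. So it exists on $[0,T)\times\Sigma$, and
$$|X|\lesssim\varepsilon w_1,\qquad|Q|\lesssim\varepsilon w_2. \tag{5.1}$$
Lemmas 5 and 7 give (1.2).

**Asymptotics.** Let $T=\infty$. Since $\|X\|_{L^\infty}$ is integrable, (2.4) gives uniform convergence of $a^{-2}h_t$ and $a^3\rho$. Since $\kappa>0$, we have $a\to\infty$, and there are two cases.

- If $\Lambda>0$, then $H\to\sqrt\lambda$ and $\int_0^\infty dt/a<\infty$. So $\ell,p,q$ are bounded, which gives $w_1=O(a^{-2})$ and $w_2=O(a^{-3})$.
- If $\Lambda=0$, then $K<0$ and $H\ge\sqrt{K_-}/a$. By (3.2) and (3.3), $w_1=O(a^{-3/2}\log a)$ and $w_2=O(a^{-5/2})$.

The stated decay now follows from (5.1).

**Completeness.** Consider a future-directed causal geodesic with affine parameter $\tau$. Write its tangent as $\mathsf e\,u+z$, where $z$ is horizontal and $|z|\le\mathsf e$. Then
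$$\frac{dt}{d\tau}=\mathsf e+v(z)\in\big[\tfrac12\mathsf e,\tfrac32\mathsf e\big],\qquad\frac{d\mathsf e}{d\tau}=-\chi(z,z)\le|X|\,\mathsf e^2.$$
So $d\log\mathsf e/dt\le2\|X\|_{L^\infty}$, and $\mathsf e$ is bounded above. On a bounded affine interval, the geodesic and its tangent therefore stay in a compact set. Hence it is future complete.

The compact spacelike slices are Cauchy, so by (LT) the solution embeds in the maximal development. Any point to the future of $\Sigma$ in that development lies on a timelike geodesic issuing from $\Sigma$. By completeness, this geodesic stays in the image. So the image is the whole future of $\Sigma$. ∎

## 6. Collapse: proofs of Theorem 2 and Corollary 3

On a ball $\{r=|x|<r_0\}$ in $\Sigma$, with $r_0=r_0(M)$ and $|K|r_0^2\le\frac14$, we can write
$$\bar\gamma=\frac{dr^2}{1-Kr^2}+r^2d\Omega^2.$$
Let $\varphi\ge0$ be smooth, radial and compactly supported in this ball. Assume that
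$$r^2\varphi\le\tfrac14,\qquad\rho_0:=3m+3\varphi+r\partial_r\varphi>0. \tag{6.1}$$
For each $x$, let $A(t,x)$ solve
$$\ddot A=-\frac{m+\varphi}{2A^2}+\lambda A,\qquad A(0)=\dot A(0)=1.$$
Then $\dot A^2=(m+\varphi)/A-(K+\varphi)+\lambda A^2$. The Lemaître–Tolman–Bondi solution [12, Ch. 18] is
$$g=-dt^2+\frac{(A+r\partial_rA)^2}{1-(K+\varphi)r^2}dr^2+r^2A^2d\Omega^2,\qquad u=\partial_t,\qquad\rho=\frac{\rho_0}{A^2(A+r\partial_rA)}.$$
It solves (1.1) as long as $A$ and $A+r\partial_rA$ are positive. It is smooth at $r=0$, because $A$ is a smooth function of $(t,\varphi(x))$. Outside the support of $\varphi$ it is the FLRW solution, so it is defined over all of $\Sigma$. Its data satisfy
$$\beta=0,\qquad k=\gamma,\qquad\gamma-\bar\gamma=\frac{\varphi\,(x\cdot dx)^2}{(1-Kr^2)(1-(K+\varphi)r^2)}. \tag{6.2}$$

**Lemma 11.** *Let $\eta=\varphi(0)$, and suppose that $f(a_1)<\eta(1-1/a_1)$ for some $a_1>1$. Then $A(t,0)$ reaches zero at a finite time $T_c$. Some dust line ends in a curvature singularity by time $T_c$, and the maximal development is future incomplete.*

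*Proof.* At the center, $\dot A^2=f_\eta(A)$ and $\ddot A=\frac12f_\eta'(A)$, where
$$f_\eta(A)=f(A)-\eta(1-1/A).$$
This function is convex, $f_\eta(1)=1$, and $f_\eta(a_1)<0$. So its first zero $A_1>1$ is simple, and $A$ cannot exceed $A_1$. By convexity, $\ddot A\le\frac12f'_\eta(A_1)<0$. Hence $A$ reaches zero in finite time.

Let $T_*\le T_c$ be maximal such that $A$ and $A+r\partial_rA$ are positive on $[0,T_*)\times\Sigma$. There are two cases.

- If $A\to0$ on some dust line as $t\to T_*$, then the angular tidal curvature $-\ddot A/A=(m+\varphi)/(2A^3)-\lambda$ blows up along it.
- Otherwise $A$ is smooth and positive up to $T_*$, and $A+r\partial_rA$ vanishes somewhere at $T_*$. Then $\rho$, and with it the scalar curvature $4\Lambda+\rho$, blows up along that line.

The solution on $[0,T_*)\times\Sigma$ embeds in the maximal development, and this geodesic cannot be continued there. ∎

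Fix a smooth radial function $\psi\ge0$ that equals $1$ for $r\le\frac12$ and is supported in $r<1$.

**Proof of Theorem 2(a).** The lower bound is Theorem 1.

For the upper bound, write $\kappa=\kappa(\infty)$. Since $r_s\le1$, we may assume that $\kappa$ is small. Then $m>\frac12$.

Take $\varphi=\eta\psi(x/r_0)$ with $2M\kappa<\eta\le\eta_0(M)$. For small $\eta_0$, (6.1) holds, and (6.2) gives $d_s\lesssim\eta$. Choose $a_1\ge1$ with
$$f(a_1)<\min\Big(\frac12,\frac\eta{2M}\Big).$$
Since $f(a)\ge1-m(1-1/a)$ for $a\geq1$, we have $1-1/a_1\ge1/(2M)$. So Lemma 11 applies, and $r_s\lesssim\eta$. Let $\eta\downarrow2M\kappa$. ∎

**Proof of Theorem 2(b).** It suffices to treat $s=3/2$. Fix $\eta>\max(0,2f(2))$ and put
$$\varphi_n(x)=\frac\eta n\sum_{l=n+1}^{2n}\psi(2^lx).$$
Constants may now depend on $\eta$. We have $\varphi_n(0)=\eta$, $|r\partial_r\varphi_n|\lesssim1/n$, and $r^2\varphi_n\to0$ uniformly. Since $m>0$, (6.1) holds for large $n$. Lemma 11 applies with $a_1=2$.

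It remains to show that $d_{3/2}\to0$. For $\phi\in C_c^\infty(\mathbb R^3)$ and $\alpha>0$, put $\phi_l=2^{l(3/2-\alpha)}\phi(2^l\cdot)$. Plancherel's theorem gives
$$|\langle\phi_l,\phi_{l'}\rangle_{\dot H^\alpha}|\lesssim2^{-|l-l'|(3/2+\alpha)},\qquad\|\phi_l\|_{L^2}\lesssim2^{-l\alpha}.$$
Hence $\big\|\sum_{l=n+1}^{2n}\phi_l\big\|_{H^\alpha}\lesssim\sqrt n$.

Apply this with $\alpha=\frac32$ and $\phi=3\psi+r\partial_r\psi$, and then with $\alpha=\frac72$ and $\phi=x_ix_j\psi$. We get
$$\|\rho_0-3m\|_{H^{3/2}}+\|x_ix_j\varphi_n\|_{H^{7/2}}\lesssim n^{-1/2}.$$
Since $H^{7/2}$ is an algebra, (6.2) gives $d_{3/2}\lesssim n^{-1/2}$. ∎

**Proof of Corollary 3.** (a) For $K\le0$ we have $m+|K|+\lambda=1$ and
$$\kappa(\infty)=|K|+\inf_{a\ge1}\Big(\frac ma+\lambda a^2\Big).$$
Taking $a=\lambda^{-1/3}$, or letting $a\to\infty$ if $\lambda=0$, shows that the infimum is at most $2\lambda^{1/3}$. If $m\ge\frac12$, it is at least $\frac12\lambda^{1/3}$. If $m<\frac12$, then $\kappa(\infty)\ge\frac12$. Thus $\kappa(\infty)\approx|K|+\lambda^{1/3}$, and Theorem 2(a) applies.

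(b) Here $a=(1+\frac32t)^{2/3}$ and $\kappa(T)=(1+\frac32T)^{-2/3}$. Theorem 1 gives existence up to
$$T=\tfrac23\big((c_0/\varepsilon)^{3/2}-1\big).$$
For the upper bound, take $\varphi=\eta\psi(x/r_0)$ with $\eta\approx\varepsilon$ chosen so that $d_s\le\varepsilon$. At the center $\dot A^2=(1+\eta)/A-\eta$. This is a cycloid of total duration $\pi(1+\eta)\eta^{-3/2}$. Lemma 11 finishes the proof. ∎
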